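# Tutte Linkages and a Connectivity Threshold for Hamiltonicity in Minor-Free Graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Tutte paths show that 4-connected planar graphs are Hamiltonian, and they can be computed efficiently. On surfaces of higher genus and in other minor-closed classes, even 5-connected graphs may be non-Hamiltonian, so there is a decision problem to solve.

We show that a longest cycle of a 5-connected graph on any fixed surface can be computed in polynomial time, with no assumption on the face-width. More generally, let $H$ be a graph that becomes planar after deleting $a\ge1$ vertices. We compute longest cycles of $(a+4)$-connected $H$-minor-free graphs in polynomial time. This connectivity is optimal for every $a$: for some such $H$, Hamiltonicity of $(a+3)$-connected $H$-minor-free graphs is NP-complete. The main tool is a Tutte-type theorem for arbitrarily many disjoint paths with prescribed ends.

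## 1 Introduction

Deciding Hamiltonicity is NP-complete for 3-connected planar graphs [10]. One more unit of connectivity removes the difficulty, since Tutte [17] proved that all 4-connected planar graphs are Hamiltonian. His proof constructs what is now called a *Tutte path* (see Section 2). We will use the following form.

**Theorem 1 (Thomassen [16]).** *In a 2-connected plane graph, a vertex of the outer cycle can be joined to any other vertex by a Tutte path that uses a prescribed edge of the outer cycle.*

The planar theory has been made algorithmic. Chiba and Nishizeki [6] find Hamiltonian cycles of 4-connected planar graphs in linear time. Schmid and Schmidt [12] compute the paths of Theorem 1 in quadratic time, and Biedl and Kindermann [4] achieve linear time when both ends are on the outer cycle.

Tutte paths also prove Hamiltonicity for 4-connected projective-planar graphs [14], 5-connected toroidal graphs [15], and 5-connected triangulations whose face-width is large in terms of the genus [18]. Each of these results identifies a class in which the answer is always yes. On general surfaces this fails, as $K_{5,6}$ and the highly connected triangulations of [2] show. To our knowledge, no polynomial-time algorithm was known for 5-connected graphs on an arbitrary fixed surface.

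**Our Results.** A graph is *$a$-apex* if deleting at most $a$ vertices makes it planar. Every graph is $a$-apex for some $a$, so the following theorem applies to every proper minor-closed class.

**Theorem 2.** *Let $a\ge1$ and let $H$ be a fixed $a$-apex graph. A longest cycle of an $(a+4)$-connected $H$-minor-free graph can be computed in polynomial time.*

Every surface excludes some $K_{3,t}$, which is 1-apex.

**Corollary 3.** *On every fixed surface, longest cycles of 5-connected graphs can be computed in polynomial time. In particular, their Hamiltonicity can be decided in polynomial time.*

The bound $a+4$ cannot be lowered for any $a$, unless P = NP.

**Theorem 4.** *For every $a\ge1$, there is an $a$-apex graph $H$ such that Hamiltonicity is NP-complete for $(a+3)$-connected $H$-minor-free graphs.*

The exponent in Theorem 2 depends on $H$, and we do not optimize constants. The graphs of Theorem 4 have unbounded genus, so we do not settle the case of 4-connected graphs on a fixed surface.

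The model for Theorems 2 and 4 is a pair of results of Dvořák and Thomas [7] on list colouring. We use their structure theorem and their plan of reducing to logarithmic treewidth. Bentert, Cavallaro and Wiederrecht [3] recently used a reduction to logarithmic treewidth for cycles through prescribed vertices; see also [13]. Their theorem requires the prescribed set to have bounded bidimensionality, which for Hamiltonian cycles means bounded treewidth.

**Our Techniques.** A Hamiltonian cycle needs every vertex, so we contract vertices instead of deleting them. Deep planar parts of the graph become *hubs*, which a closed walk may visit any number of times. The contracted graph has treewidth $O(\log n)$.

The difficulty is to turn such a walk back into a cycle, since it may enter a hub arbitrarily often. We surround the hub by a curve that is locally shortest for a weight *depending on the walk* (Section 4). This yields a cut condition under which the whole interior can be covered (Section 3). The covering paths are built one at a time along the boundary and are later rerouted to absorb what they missed. That rerouting adapts a step in Thomassen's proof of Theorem 1; see also [12].

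## 2 Preliminaries

Graphs are simple unless called multigraphs. For a vertex set or subgraph $J$, let $N(J)$ be its set of neighbours outside $J$.

A *bridge* of a path $P$ is an edge outside $P$ with both ends on $P$, or a component of $G-V(P)$ together with its edges to $P$. Its *attachments* are its vertices on $P$. A path in a 2-connected plane graph is a *Tutte path* if every bridge has at most three attachments, and at most two if it contains an edge of the outer cycle.

**Lemma 5.** *Let $B$ be a 2-connected plane graph, and let $l,r,v$ be distinct vertices of its outer cycle $C$. There is an $l$–$r$ path $P$ through $v$ such that every component of $B-V(P)$ either avoids $C$ and has at most three neighbours, or meets $C$ in a single subpath and has exactly two neighbours.*

*Proof.* Apply Theorem 1 with an edge of $C$ at $v$. Since $P$ has at least three vertices on $C$, any two components of $C-V(P)$ together have at least three neighbours. So they lie in different bridges. ∎

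The next lemma lets us reconnect a closed walk with little nesting.

**Lemma 6.** *Let $\nu$ be a perfect matching on a non-empty set of points on a line. There is a non-crossing perfect matching $\mu$ such that $\nu\cup\mu$ is a single alternating cycle. Moreover, $\mu$ has a pair $xy$ such that the intervals spanned by its other pairs avoid $x$ and $y$ and cover no point more than twice.*

*Proof.* While at least four points remain, let $p_1,p_2,p_3$ be the first three. Pair $p_2p_3$ if $p_2p_3\notin\nu$, and pair $p_1p_2$ otherwise. Delete the two paired points and join their former mates in $\nu$. This closes no cycle. The last two points are $x$ and $y$. The intervals arising from each of the two rules are pairwise disjoint. ∎

## 3 Tutte Linkages

### 3.1 Taut Instances

An *instance* is a multigraph $D$ drawn in a closed disc that meets the boundary circle only in vertices, with the following additional structure.

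- The vertices not on the circle are *inner* and induce a simple graph. The open arcs between consecutive boundary vertices are *gaps*.
- Every boundary vertex is a *post* or a *terminal*. Terminals have degree one and are pairwise non-adjacent.
- Two terminals are *free*. The others are partitioned into *pairs*.
- Each pair has a *segment*, which is one of the two closed boundary arcs between its terminals. Any two segments are nested or disjoint. Each segment contains a post and no free terminal.
- There may be a *mark*, which is a point of a gap lying in no segment. It is used only in Section 3.3.

The *height* of $D$ is the largest number of segments through a point.

A *linkage* consists of disjoint paths that avoid the posts: one joining each pair and one joining the free terminals. Its *leftovers* are the components that remain after deleting its vertices and all posts. It is a *Tutte linkage* if every leftover has at most four neighbours in $D$.

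A *chord* is a simple curve that joins two distinct non-terminal points of the circle, otherwise lies in the open disc, and meets $D$ only in vertices. Its *order* is the number of inner vertices on it. Its *sides* are the two closed boundary arcs between its ends.

A terminal in a side $I$ is *open* if it is free or its segment is not contained in $I$. Let $o(I)$ be the number of open terminals in $I$. If both ends of the chord are posts and $I$ does not contain the mark, let $p(I)$ be the number of posts in the interior of $I$. Otherwise let $p(I)=0$. A side $I$ of a chord of order $k$ is *good* if

$$o(I)+p(I)\le k,\qquad\text{or}\qquad o(I)=0\ \text{ and }\ p(I)\le1 .$$

For the induction, every point $z$ of the circle has a *level* $\lambda(z)$, which is initially zero. The instance is *$L$-taut* if every chord with ends $z,z'$ and order at most $L-\lambda(z)-\lambda(z')$ has a good side.

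**Theorem 7.** *Every unmarked 120-taut instance with all levels zero, height at most six and at least $6^{13}$ posts has a Tutte linkage. It can be computed in polynomial time.*

### 3.2 Removing a Pair

In this subsection, $D$ is $L$-taut with $L\ge13$, and all levels are at most six. Thus every chord of order at most one has a good side.

Let $S$ be a boundary arc from a terminal $x$ to a terminal $y$. Suppose its interior contains posts $u_1,\dots,u_j$ in this order, with $j\ge1$, and no terminal. We assume that either $S$ is a segment, or $x,y$ are the only terminals and the mark is not between $u_1$ and $u_j$ on $S$.

There is an $x$–$y$ path avoiding the posts. Otherwise, a chord of order zero would separate $x$ from $y$, and both its sides would contain an open terminal. Choose such a path $Q$ so that the region $\Omega$ between $Q$ and $S$ is minimal.

**Lemma 8.** *There is a map $\pi:E(Q)\to\{1,\dots,j\}$, non-decreasing along $Q$, with the following properties.*

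1. *The face in $\Omega$ at an edge $e$ is incident with $u_{\pi(e)}$, and $\pi(e)$ depends only on this face.*
2. *The first value is 1, the last is at least $j-2$, and consecutive values differ by at most two.*
3. *No edge in the interior of $\Omega$ joins two vertices of $Q$. Every component of $D-V(Q)-\{\text{posts}\}$ in $\Omega$ has at most one neighbour on $Q$ and at most three neighbouring posts.*
4. *Let $v$ lie between consecutive edges $e,e'$ of $Q$. If $u_i$ is joined to $v$ within $\Omega$, directly or through such a component, then $\pi(e)\le i\le\pi(e')$.*

*Proof.* By minimality, no path in $\Omega$ that avoids the posts leaves $Q$ and returns to it at another vertex. Hence the face in $\Omega$ at each edge $e$ is incident with a post. Let $\pi(e)$ be the least index of such a post.

Draw a curve through this face from $e$ to $u_{\pi(e)}$. These curves can be drawn without crossings, so $\pi$ is monotone. They divide $\Omega$ into sectors, which gives (4).

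Since $x$ and $y$ have degree one, the first face is incident with $u_1$ and the last with $u_j$. So any two indices compared in (2) are equal, or their posts are joined by a chord of order at most one. The side of that chord not contained in $S$ contains both free terminals and is not good. Its other side therefore has at most one post in its interior. This proves (2). Each sector thus meets at most three posts, which gives (3). ∎

Now let $S$ be a segment. Call $\{u_{2i-1},u_{2i}\}$ the $i$th *group*; the last group may be a singleton. Assign each inner vertex of $Q$ to the group of $u_{\pi(e)}$, where $e$ is the preceding edge of $Q$. This partitions the inner vertices of $Q$ into subpaths, called *pieces*.

To *remove the pair* $xy$, we do the following.

- Delete $x,y,u_1,\dots,u_j$ and everything in the interior of $\Omega$.
- Delete the edges of $Q$ between pieces.
- Contract each piece to a new post, placed on $S$.
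- Give every point of $S$ the level $1+\max_S\lambda$.

Call the resulting instance $D'$.

**Lemma 9.** *The removal creates at least $j/6$ posts, and $D'$ is $L$-taut.*

*Proof.* Consider all edges of $Q$ but the last. By Lemma 8(2), their values reach at least $j-4$ without skipping a group. So there are at least $\max\{1,(j-4)/2\}\ge j/6$ pieces.

Consider a chord of $D'$ of order $k$ to which the tautness condition applies. If an end is a gap point in $S$, slide it to an adjacent new post. This preserves $o$ on both sides and cannot decrease $p$. If the ends now coincide, one side contained no terminal and was good. We may therefore assume that every end in $S$ is a new post.

We *lift* the chord to $D$. An end at a new post corresponds to a vertex of its piece. Continue through that vertex to a post of its group, using Lemma 8(1). Each such extension raises the order by one and lowers the level of the end by at least one. Hence the lifted chord has a good side $I$. Let $I'$ be the corresponding side in $D'$.

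Suppose first that $I\not\subseteq S$, and let $h\in\{0,1,2\}$ be the number of extensions. Exactly $h$ of $x,y$ are open in $I$, and all other terminals keep their status. So $o(I)=o(I')+h$. Every new post in the interior of $I'$ has its whole group in the interior of $I$, so $p(I)\ge p(I')$. Since the lifted order is $k+h$, the side $I'$ is good.

If $I\subseteq S$, then $o(I')=0$ and $2p(I')\le p(I)\le k+2$. Hence $p(I')\le\max\{k,1\}$, and again $I'$ is good. ∎

**Lemma 10.** *A Tutte linkage of $D'$ can be extended to a Tutte linkage of $D$.*

*Proof.* Contract the pieces in $D$ without deleting anything. By Lemma 8(3), the given linkage together with the contracted $Q$ is a Tutte linkage of this graph. We restore the pieces one at a time, each time replacing the piece by a path with the same ends.

Let $P$ be the piece just restored. Every leftover adjacent to $P$ has at most three neighbours outside $P$. Let $G_P$ be the graph induced by $P$ and these leftovers.

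Let $B$ be a 2-connected block of $G_P$ containing an edge of $P$. It meets $P$ in a subpath $P'$ with ends $l$ and $r$. By Lemma 8(1) and (3), the outer cycle of $B$ consists of $P'$ and another $l$–$r$ path $F$. The interior of this cycle contains no post and no vertex of the linkage. The inner vertices of $F$, if any, lie in a single leftover.

Say that $b\in V(B)-\{l,r\}$ *sees* $w\notin V(G_P)$ if $w$ is adjacent to $b$ or to a component of $G_P-V(B)$ attached at $b$. Then:

- vertices in the interior of the outer cycle see nothing;
- inner vertices of $P'$ see only the group of $P$, by Lemma 8(4);
- inner vertices of $F$ together see at most three vertices.

To examine the last case, contract the attached components into the inner vertices of $F$. The edges from these vertices to the vertices they see are linearly ordered along the outer side of $F$.

The ends of these edges never occur in an order $w,w',w$ with $w\ne w'$. Otherwise, the two edges to $w$ and a subpath of $F$ form a cycle separating $w'$ from $l$. But neither $w'$ nor $l$ can be inside this cycle. Each is a post or lies on a linkage path, and such a path has both ends on the circle and meets the cycle at most in $w$.

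The sequence of ends therefore has at most three constant runs. If there are three, let $v$ be a vertex of $F$ incident with an edge of the middle run. Otherwise, let $v$ be any vertex of the outer cycle other than $l$ and $r$. After deleting $l,r,v$ from the outer cycle, each remaining subpath sees at most two vertices. Replace $P'$ by the path of Lemma 5, and do this for every such block $B$.

A new leftover that meets one of these blocks has at most three neighbours, or at most $2+2$. Any other leftover in $G_P$ has one neighbour in $G_P$ and at most three outside. Leftovers outside $G_P$ are unchanged. So we again have a Tutte linkage, and it still avoids the interior of $\Omega$. ∎

### 3.3 Two Terminals

Once all pairs are removed, Lemma 5 does not yet apply directly, because a leftover might be adjacent to many posts. We first thin out the posts by routing the two free terminals in a double spiral.

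**Lemma 11.** *Let $D$ be an unmarked instance with no pairs and at least $6^7$ posts. If every chord of order at most 100 has a good side, then $D$ has a Tutte linkage.*

*Proof.* Let $x,y$ be the terminals. We may discard components that do not meet the circle.

The *distance* of two boundary points is the smaller number of boundary vertices strictly between them. The points are *close* if their distance is at most 100. We use the following fact.

(∗) Two boundary points are close if they are joined by a curve whose interior meets $D$ only in at most 90 inner vertices.

Indeed, each end can be prolonged to a post by passing at most one terminal and its neighbour. That neighbour is inner, since an $x$–$y$ path avoiding the posts exists. If the two posts differ, a good side between them has at most 92 boundary vertices in its interior.

*Choosing a slit.* Divide the circle into arcs $A_1,A_2,A_3$ with at least 600 boundary vertices each, such that no point of $A_1$ is close to $x$ or $y$. Grow a breadth-first forest from the boundary vertices in the vertex–face incidence graph, and colour every node by the arc of its root.

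Triangulate the disc by joining each face node to the corners of its face. By Sperner's lemma, some triangle has all three colours. Let $u\in A_1$ be one of its three roots. Another root $u'$ has distance more than 250 from $u$, as otherwise $A_1$ would have fewer than 600 vertices.

The two root paths, joined through the face node of the triangle if necessary, form a simple curve $Z$ from $u$ to $u'$. Call the root path of $u$ its *first part* and the rest its *second part*.

The *depth* of a node is the number of inner vertices on its root path. A curve that starts close to $u$ and passes at most 20 inner vertices cannot reach the second part. If it did, it would reach it at depth at most 20, and (∗) would make its start close to $u'$.

In particular, the first part begins with $u,f_0,s_1,f_1,\dots,s_6,f_6$, where the face $f_i$ and the vertex $s_i$ have depth $i$.

Cut the disc along $Z$ from $u$ to a point of $f_6$, and let this point be the mark. The post $u$ splits into posts $u_L,u_R$. Each $s_i$ splits into two vertices. Move these into the interior and attach new terminals $l_i$ and $r_i$ to them. After naming $x,y$ suitably, the boundary order is

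$$\text{mark},\ l_6,\dots,l_1,\ u_L,\ \dots,\ y,\ \dots,\ x,\ \dots,\ u_R,\ r_1,\dots,r_6 .$$

Take the nested pairs $xr_1$, $yr_2$ and $l_ir_{i+2}$ for $1\le i\le4$, and let $l_5,l_6$ be free. Call this instance $D^*$, with all levels zero. Closing the slit turns a Tutte linkage of $D^*$ into a single $x$–$y$ path, which is a Tutte linkage of $D$.

*The instance $D^*$ is 13-taut.* Consider a chord of order $k\le13$.

First let both ends be on the old circle. Suppose an end is in a gap.

- If the chord separates $x$ from $y$, then $k\ge1$, and the side avoiding the slit is good.
- Otherwise, either one side contains no terminal and is good, or we can slide the ends to distinct posts.

So assume that both ends are posts. By the hypothesis on $D$, the side avoiding the slit is good, unless the ends are close to $u$ and on opposite sides of the slit.

If instead one end is on the slit, then by (∗) the other is on the slit or close to $u$.

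In all remaining cases, each end thus lies on the left or right *bank*. A bank consists of one side of the slit and the adjoining old boundary points close to $u$. Let the two ends lie above $h$ and $h'$ terminals of their banks, counted from $u$.

- If they are on the same bank, one of them is on the slit. The side between them has $p=0$ and contains $|h-h'|$ terminals. Comparing depths gives $k\ge|h-h'|$.
- If they are on opposite banks, the chord meets the uncut portion of $Z$. It does so in the first part, hence at depth at least six. So $k\ge(6-h)+(6-h')$, which is the number of terminals in the side containing the mark.

In both cases there is a good side.

*The last path.* Remove the six pairs, innermost first. By Lemma 9, we obtain a 13-taut instance with levels at most six and posts $w_1,\dots,w_m$, where $m\ge6$.

Let a post of $D^*$ *represent* itself, and let a new post represent everything represented by its group. Each of the last four segments contains all current posts, and only the last group can be a singleton. Hence each of $w_1,\dots,w_{m-1}$ represents at least 16 posts of $D^*$.

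Apply Lemma 8 to the free terminals and the arc containing all posts. Choose an edge of $Q$ with $\pi$-value 2 or 3, and let $v$ be an end of it that is inner. Delete the posts, add the edge $l_5l_6$ along the gap between these terminals, and let $B$ be the block containing this edge. Its outer cycle is $Q+l_5l_6$.

Take the $l_5$–$l_6$ path through $v$ given by Lemma 5. It does not use the added edge. By Lemmas 5 and 8, every leftover avoiding $Q$ has at most four neighbours.

Any other leftover meets $Q$ in the interior of a subpath from $q$ to $q'$, and $q,q'$ are its only neighbours in $B$. Let $e,e'$ be the first and last edge of this subpath. The neighbouring posts have indices between $\pi(e)$ and $\pi(e')$. It remains to show that $\pi(e')-\pi(e)\le1$.

Suppose not. Some inner face of $B$ is incident with both $q$ and $q'$, so a chord of order two joins $w_{\pi(e)}$ to $w_{\pi(e')}$. One side has $w_{\pi(e)+1}$ in its interior. The leftover lies entirely before or after $v$ on $Q$, so the other side has $w_4$ or $w_1$ in its interior.

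Lift this chord through the six removals and close the slit. We obtain a chord of $D$ between two posts, of order at most 14, with at least 15 posts in the interior of each side. Neither side is good, a contradiction.

So our path is a Tutte linkage, and Lemma 10 extends it to one of $D^*$. ∎

### 3.4 Proof of Theorem 7

Remove all pairs, innermost first. No level exceeds six. By Lemma 9, at least $6^7$ posts remain, and every chord of order at most 108 has a good side. Apply Lemma 11, and then undo the removals by Lemma 10. Apart from elementary graph searches, the construction uses polynomially many calls to Theorem 1, each of which takes quadratic time [12]. ∎

## 4 Contracting to Logarithmic Treewidth

Let $G_0$ be a graph and $Z\subseteq V(G_0)$. A vertex of $G_0$ is *remote* if it is not in $Z\cup N(Z)$. Let $\mathcal K$ be a family of disjoint sets of remote vertices, called *hubs*.

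For a multigraph $G\supseteq G_0$, obtain $G/\mathcal K$ by identifying the vertices within each hub and deleting loops. A *route* is a connected subgraph of $G/\mathcal K$ in which hubs have even degree, all other vertices have degree two, and some vertex is neither remote nor a hub. It *represents* its ordinary vertices and all vertices of its hubs.

**Theorem 12.** *Fix $g$ and $b$. Let $G_0$ be an $n$-vertex graph embedded in a surface of Euler genus at most $g$, and let $|Z|\le b$. Suppose that every non-empty set $J$ of remote vertices has at least five neighbours, unless $J\cup N(J)$ contains all remote vertices. Then a family $\mathcal K$ with the following properties can be computed in polynomial time.*

1. *$G_0/\mathcal K$ has treewidth $O(\log n)$.*
2. *Let $G\supseteq G_0$ have no additional edges at remote vertices. Every route can be turned, in polynomial time, into a cycle of $G$ containing all vertices it represents. Only edges between remote vertices are changed.*

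### 4.1 Choosing the Hubs

We treat the components of $G_0$ separately, so assume that $G_0$ is connected and cellularly embedded. Add a node in every face and join it to all corners of that face. This gives a triangulation $G^+$, possibly with parallel edges. All distances in this section are measured in $G^+$.

Take a breadth-first tree of $G^+$. The tree–cotree construction [8] gives a connected subgraph $\Lambda$ that contains $Z$ and whose complement in the surface is an open disc. Its vertices lie on at most $2g+b+1$ root paths of the tree. From now on, the *depth* of a node is its distance from $\Lambda$. Vertices of depth at least two are remote.

Put $L=120$, define $\beta>1$ by $\beta^{10L}=1+1/(2L)$, and let

$$r=\lceil\log_\beta(2n)\rceil+20\cdot6^{13}.$$

For $d\ge r+4$, a *$d$-branch* is a component $K$ of the subgraph of $G^+$ induced by the nodes of depth at least $d$. It is *wide* if two nodes of $N(K)$ have distance more than $4r$.

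The hubs are the inclusion-wise maximal wide branches, restricted to $V(G_0)$. Distinct hubs are disjoint and non-adjacent.

**Lemma 13.** *A connected graph of bounded genus has treewidth $O(\rho)$ if it has a tree-decomposition in which every bag is covered by a bounded number of balls of radius $\rho\ge1$.*

*Proof.* Let $\Gamma_k$ be the triangulated $k\times k$ grid with one corner joined to all boundary vertices. By [9], a connected graph of bounded genus and treewidth $w$ can be contracted to $\Gamma_k$ with $k=\Omega(w)$. Contraction preserves our hypothesis.

Consider the central subgrid of vertices at distance more than $2\rho$ from the boundary. The unions of one of its rows and one of its columns are connected and pairwise intersecting. So some bag meets all of them, and therefore meets every row or every column. A ball of radius $\rho$ meets at most $2\rho+1$ rows and at most $2\rho+1$ columns of this subgrid. Hence $k=O(\rho)$. ∎

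*Proof of Theorem 12(1).* Contract the maximal wide branches of $G^+$. We construct a tree-decomposition as in Lemma 13, with $\rho=O(r)$.

For every branch $K$, the set $N(K)$ is connected. This holds because $K$ lies in a disc of a triangulation, and both $K$ and $G^+-K$ are connected.

Let $\ell(v)$ be the distance of $v$ from the root of the breadth-first tree. Let the bag $B_i$ contain the nodes of depth less than $r+4$ with $\ell\in\{i,i+1\}$. For each $(r+4)$-branch $K$ adjacent to one of these nodes, add the contracted $K$ if it is wide, and add $N(K)$ otherwise. Since $N(K)$ is connected, every node occurs in an interval of these bags.

All of $B_i$ lies within distance $O(r)$ of the nodes of $\Lambda$ with $|\ell-i|\le r+5$. These nodes are covered by $2g+b+1$ paths of length $O(r)$.

For every $d$-branch $K$ that is not contained in a wide branch, create one more bag. It contains $N(K)$, the nodes of $K$ of depth $d$, and the contracted wide $(d+1)$-branches in $K$. This bag lies in a ball of radius $4r+2$. If $d=r+4$, attach it to a bag $B_i$ containing $N(K)$. Otherwise attach it to the bag of the $(d-1)$-branch containing $K$.

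This is the required tree-decomposition. ∎

### 4.2 Opening a Hub

We now prove Theorem 12(2). Hubs not used by the route can be ignored. Among the others, choose a $d$-branch $K$ with $d$ minimum. We change the route so that it visits the vertices of $K$ individually and loses no represented vertex. Repeating this proves the claim.

Take an Euler tour $W$ of the route. Applying Lemma 6 to the edges around each hub in turn, we may assume that $W$ does not cross itself at any hub.

*The initial disc.* Let $K^-$ be the component of the nodes of depth at least $d-r$ that contains $K$. The vertex–face edges of $G^+$ divide the surface into quadrilaterals. Take the union of those meeting $K^-$, and fill its holes within the complement of $\Lambda$.

The result is a disc containing $K$. Its boundary meets $G_0$ only in vertices, and the boundary nodes have depth between $d-r-2$ and $d-r$. All nodes in the disc have depth at least $d-r-2\ge2$, so all its vertices are remote.

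We *cut* along this boundary as follows. For each vertex $s$ on the curve, keep only its edges on the side containing $K$.

- If none of these edges is in $W$, then $s$ becomes a post.
- If one is in $W$, move $s$ into the interior and attach a new terminal to it.
- If two are in $W$, split $s$ into two vertices, each receiving an interval of the edges that includes one edge of $W$. Treat both as in the previous case.

The walk $W$ now consists of *inner arcs*, which join terminals within the disc, and *outer arcs*. In the third case, the two new terminals are joined by a trivial outer arc. Suppose we replace the inner arcs by disjoint paths that avoid the posts and form a single closed walk with the outer arcs. After undoing the splits, this walk still visits each ordinary vertex at most once.

*Shortening the boundary.* Give each post weight two and each terminal weight one. The *far side* of a chord is the side that it separates from $K$. As long as cutting along some chord of order at most $L$ lowers the total boundary weight, we perform that cut, by the same three rules. This happens at most $2n$ times.

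We claim that all boundary vertices keep depth at most $d-10L$, where a terminal or a copy has the depth of its original vertex. In particular, the chords considered stay away from all hubs of the route.

Consider the potential

$$\Phi=\sum_v \operatorname{weight}(v)\,\beta^{\operatorname{depth}(v)},$$

summed over the boundary vertices. Initially $\Phi\le2n\beta^{d-r}$.

Suppose a cut creates vertices of total weight $w\le2L$ and maximum depth $\delta$. Starting at one end of the chord, take removed boundary vertices until their weight exceeds $w$. Consecutive boundary vertices lie on a common face of $G_0$, and so do consecutive vertices of the chord. All the vertices taken thus have depth at least $\delta-10L$. They contributed at least

$$(w+1)\beta^{\delta-10L}\ge w\beta^\delta$$

to $\Phi$. So $\Phi$ never increases, and the claim follows from the choice of $r$.

Let $D$ be the graph in the final disc, with the hubs uncontracted. Its boundary traces a closed vertex–face walk in $G^+$ that separates $K\cup N(K)$ from $\Lambda$. Every node of $N(K)$ is within distance $r+1$ of this walk. Since $K$ is wide, the walk contains at least $r-1$ distinct vertices of $G_0$.

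*The cut inequality.* Choose an inner arc through $K$ and declare its terminals free. Every other inner arc defines a pair, whose segment is the boundary arc that it separates from the free terminals.

Consider a chord of order $k\le L$ with far side $I$. Suppose that $I$ has $q$ posts in its interior, has $o$ open terminals, and contains $c$ whole segments.

Cutting along the chord would remove weight $2q+o+2c$. It would create weight one at each vertex where $W$ crosses the chord, and weight two at each other inner vertex of the chord. Every open terminal accounts for a separate crossing, so the new weight would be at most $2k-o$. As the cut is no improvement,

$$q+o+c\le k. \tag{1}$$

*Reducing the height.* Keep each pair whose segment is not the outermost of a chain of five nested segments. Order all remaining terminals along the circle, starting at a free terminal. The outer arcs and the kept pairs induce a perfect matching $\nu$ on them.

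Re-pair these terminals by Lemma 6, declaring its special pair free. The new pattern has height at most six and forms a single closed walk with the outer arcs. Add an isolated post to every segment that has no boundary vertex in its interior. We now have an instance.

We show that the far side $I$ above is good. Let $c_1$ be the number of kept segments contained in $I$, and let $m_1$ of them be innermost. Let $c_2=c-c_1$, and let $c_2'$ be the number of new segments contained in $I$.

The number of open terminals is now $o'=o+2c_2-2c_2'$. At most $m_1+c_2'$ added posts count towards $p(I)$. By (1),

$$o'+p(I)\le k-(c_1-m_1)+(c_2-c_2').$$

If $c_2=0$, the right-hand side is at most $k$.

If $c_2>0$, then $I$ contains four nested kept segments, so $c_1-m_1\ge3$. Each end of $I$ lies in at most two new segments. Hence at most six re-paired terminals, including the free ones, are open. This gives $c_2-c_2'\le3$, and the right-hand side is again at most $k$.

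Thus the instance is 120-taut.

*Covering the disc.* If there are $N$ posts, then there are at most $12N+2$ terminals, since every segment contains a post and the height is at most six. So $13N+2\ge r-1$, which gives $N\ge6^{13}$. By Theorem 7, there is a Tutte linkage.

Every inner vertex created by a cut is adjacent to a terminal and hence lies on the linkage. A leftover $J$ would therefore be a set of remote vertices with at most four neighbours in $G_0$. The boundary walk contains more than four remote vertices outside $J$, so this contradicts the hypothesis of Theorem 12.

Hence the linkage covers all inner vertices of $D$. Substituting it for the inner arcs of $W$ gives the desired route, in which all hubs in the disc have been opened. Each step takes polynomial time, since chords of order at most $L$ can be enumerated. ∎

## 5 A Polynomial Time Algorithm

A *vortex of depth $k$* with boundary $v_1,\dots,v_m$ is a graph with a path-decomposition $X_1,\dots,X_m$ such that $v_i\in X_i$ and $|X_i|\le k$. It is attached to an embedded graph by placing $v_1,\dots,v_m$, in order, on the boundary of an otherwise empty disc. An *adhesion set* of a tree-decomposition is the intersection of two adjacent bags.

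**Theorem 14 (Dvořák and Thomas [7, Section 1.3]).** *For every $a$-apex graph $H$ with $a\ge1$, there is a constant $k$ with the following property. Given an $H$-minor-free graph $G$, one can compute in polynomial time a tree-decomposition $(V_t)$ and graphs $G_t\supseteq G[V_t]$ on its bags such that:*

1. *the adhesion sets at $t$ are cliques of $G_t$;*
2. *after deleting at most $k$ vertices, called apices, $G_t$ consists of a graph embedded in a surface of Euler genus at most $k$ and at most $k$ disjoint vortices of depth at most $k$;*
3. *every triangle of the embedded graph bounds a face;*
4. *at most $a-1$ apices have a neighbour in the embedded graph outside the vortices.*

Corollary 3 does not depend on this theorem, as one bag without apices or vortices suffices there.

*Proof of Theorem 2.* Compute this decomposition. Merge every bag that is contained in an adjacent bag into that bag. Now every adhesion set separates $G$ and has at least $a+4$ vertices. By (1) and (2), its size is also bounded above by a constant.

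Call an embedded vertex *plain* if it is in no vortex. No adhesion set contains a plain vertex. Otherwise, (4) would give a $K_5$ in the embedded graph. Each of its edges lies in three triangles, contradicting (3). So all edges of $G$ at a plain vertex of $G_t$ lie in $G_t$. Delete from $G_t$ those edges at plain vertices that are not edges of $G$.

*The tables.* Root the tree. Let $S_t$ be the adhesion set between $t$ and its parent, with $S_t=\emptyset$ at the root. Let $G^t$ consist of the edges of $G$ in the bags at or below $t$, except those inside $S_t$.

Let $U\subseteq S_t$, and let $\sigma$ be a matching of new edges on $U$. A subgraph $F$ of $G^t$ has *type* $(U,\sigma)$ if $F+\sigma$ is a cycle that meets $S_t$ exactly in $U$. There are only constantly many types.

Working upwards, we store a subgraph with the most edges for each type with $\sigma\ne\emptyset$. For $\sigma=\emptyset$, we only record the longest cycle found so far.

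Consider a cycle $F+\sigma$ at $t$ that is not contained in a single child graph $G^s$. Its part in $G^s$ is empty or has a type determined by the rest of the cycle. Replacing this part by the stored subgraph of that type gives a cycle that is at least as long.

Each child $s$ can therefore be replaced by a choice among constantly many *options*, including the empty one. An option describes a stored subgraph by virtual edges between consecutive vertices of $S_s$ on its paths. Its weight is its number of vertices outside $S_s$.

*One bag.* For each type $(U,\sigma)$ at $t$, we proceed as follows.

1. Guess a vertex $z\in V_t$ of the cycle, and the at most $2(a-1)$ cycle edges between apices and plain vertices. Delete all other edges between apices and plain vertices.
2. In the disc of each vortex, add a path through its boundary vertices and a new centre adjacent to all of them. Let $G_0$ be the resulting embedded graph. Let $Z$ consist of the centres, the plain ends of the guessed edges, and $z$ if it is plain.
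3. Compute the hubs of Theorem 12.
4. Find a heaviest route that contains $z$ and $\sigma$ and meets $S_t$ exactly in $U$. Besides $\sigma$, it may use edges of $G^t$ within $V_t$, and it uses one whole option of each child. Its weight is the number of represented vertices plus the weights of its options.
5. Convert the route into a cycle by Theorem 12(2), and expand the options.

We keep the best result over all guesses.

Theorem 12 applies in Step 3. Remote vertices are plain, so a set of them has at most $a-1$ neighbours in $G$ beyond its neighbours in $G_0$. The required condition then follows because $G$ is $(a+4)$-connected.

For the right guesses, an optimal cycle contracts to a route whose weight is at least its length. Conversely, Step 5 turns any route into a cycle of the required type whose length is at least the weight of the route. So the tables are correct, and the longest cycle recorded is a longest cycle of $G$.

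*Running time.* It remains to implement Step 4. Take a tree-decomposition of $G_0/\mathcal K$ of width $O(\log n)$. Replace each vortex boundary vertex $v_i$ by its set $X_i$, and add the apices to all bags. This shows that $G_t/\mathcal K$ has treewidth $O(\log n)$.

A decomposition of width $w=O(\log n)$ can be found in time $2^{O(w)}n^{O(1)}$ [11]. Every option, and also $\sigma$, lies in a clique and hence in a bag.

We use the rank-based dynamic program of Bodlaender, Cygan, Kratsch and Nederlof [5]. Their reduction theorem takes a family of weighted partitions of a $w$-set and returns a subfamily of size at most $2^{w-1}$. For every partition $q$, the subfamily preserves the optimal weight of a member whose join with $q$ has a single class. The reduction takes time $2^{O(w)}$ times a polynomial in the size of the family.

A state records the degree $0$, $1$ or $2$ of each ordinary bag vertex. For each hub in the bag, it records whether the degree is zero, odd, or positive and even. For each state we keep weighted partitions describing the components of the partial route. The degree conditions are checked, and vertex weights added, when a vertex is forgotten. At one bag per child we branch over its options and insert their edges.

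There are $2^{O(w)}$ states, so Step 4 takes time $2^{O(w)}n^{O(1)}$, which is polynomial. ∎

## 6 Proof of Theorem 4

An *A-trail* of a plane graph is an Euler tour in which consecutive edges are consecutive around their common vertex. Deciding whether a simple 3-connected plane Eulerian graph $E$ has an A-trail is NP-complete [1].

Replace each vertex $v$ of $E$ by a facial cycle $C_v$ with one *corner* for each incident edge. The A-trails of $E$ correspond to the Hamiltonian cycles of this cubic graph that use all edges of $E$. We will force these edges, and raise the connectivity by adding edges that no Hamiltonian cycle can use.

*The plane part.* Choose an edge $e_0$ on the outer face of $E$. Take a spanning tree of the dual of $E$ that avoids $e_0$, rooted at the outer face. Subdivide every edge of $E$ that is not dual to a tree edge by one *black* vertex.

Process the inner faces $f$ of $E$ from the leaves upwards. Let $e_f$ be the edge between $f$ and its parent. The rest of the current boundary of $f$ is a path. Let $v_1,\dots,v_m$ be its corners and black vertices, in order, so that $e_f=v_1v_m$. Subdivide $e_f$ into the path

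$$v_1\,t_0\,u_0\,t_1\,u_1\cdots t_m\,u_m\,t_{m+1}\,v_m ,$$

where the $t_i$ are black and the $u_i$ are the *white vertices of $f$*.

Triangulate $f$ with the following *diagonals*:

- the edges $u_{i-1}u_i$, $u_{i-1}v_i$ and $u_iv_i$ for $1\le i\le m$;
- an edge from $u_i$ to the white vertex between $v_i$ and $v_{i+1}$, whenever there is one.

The number of black vertices on $e_f$ exceeds the total on the child edges by $O(|f|)$, where $|f|$ is the length of $f$ in $E$. So the resulting simple plane graph $\Pi$ has polynomial size.

**Lemma 15.** *No set of at most three vertices separates another vertex of $\Pi$ from the outer cycle.*

*Proof.* We first show that every triangle is facial. A triangle contains a diagonal and hence a white vertex. Choose such a vertex $u$ whose face $f$ is closest to the root. Any neighbour of $u$ outside the boundary of $f$ is a white vertex of the parent face, and so is not in the triangle. By construction, the other neighbours of $u$ induce a path whose edges form faces with $u$. So the triangle is a face.

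Each white vertex is adjacent to at most two corners, and if there are two, they are consecutive on one $C_v$. No black vertex has two neighbours on one $C_v$. Thus non-consecutive corners of $C_v$ are non-adjacent and have no common neighbour outside $C_v$.

A separation as in the statement would give a closed curve through inner faces and at most three vertices that encloses a vertex. The only non-triangular inner faces are the disjoint cycles $C_v$. So the curve yields parallel edges, a non-facial triangle, or a pair of corners of the kind just excluded. ∎

Delete the black vertex on $e_0$, and attach new vertices $x$ and $y$ of degree one to the two corners of $e_0$. Call this plane graph $R$.

**Lemma 16.** *$R$ has a Hamiltonian path if and only if $E$ has an A-trail.*

*Proof.* A Hamiltonian path of $R$ has ends $x$ and $y$. We show, from the root downwards, that it uses no diagonal.

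The outer face has no diagonals. Suppose no diagonal in the parent of $f$ is used. Then each black vertex on $e_f$ has only two available edges, so the path contains all of the subdivided $e_f$. The white vertices of $f$ now have both their path edges. Every diagonal in $f$ has such a vertex as an end, so none is used.

It follows that the path contains every subdivided edge of $E$ other than $e_0$. Closing it along $e_0$ gives an A-trail. The converse is immediate. ∎

*The final graph.* Let $O$ be the set of vertices on the outer face of $R$. Add a set $A$ of $a+3$ vertices: four are joined to all of $O$, and $a-1$ are joined to all of $R$. Add a set $A'$ of $a+2$ further vertices, each joined to all of $A$. Call the result $G$.

The graph $G-A$ has exactly $|A|$ components, so a Hamiltonian cycle of $G$ traverses $R$ in one path. Conversely, every Hamiltonian path of $R$ extends through $A\cup A'$ to a Hamiltonian cycle. By Lemma 16, $G$ is Hamiltonian exactly if $E$ has an A-trail.

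To check the connectivity, delete at most $a+2$ vertices. Some vertex of $A$ survives, and the surviving part of $A\cup A'\cup O$ is connected. Consider any other surviving vertex. If one of the $a-1$ vertices joined to all of $R$ survives, the two are adjacent. Otherwise at most three vertices of $R$ were deleted, and the vertex reaches $O$ by Lemma 15. Hence $G$ is $(a+3)$-connected.

It remains to find the excluded minor. Consider the graphs that become plane after deleting a set $X$ of at most $a-1$ vertices and a set $Y$ of at most $a+6$ vertices, with all remaining neighbours of $Y$ on the outer face. This class contains $G$. It is minor-closed, because deleting a vertex of the outer face puts its neighbours on the outer face.

Let $H$ be the complete join of $K_a$ with $2a+6$ disjoint copies of $K_4$. This graph is $a$-apex. For any choice of $X$ and $Y$ in $H$, some $K_4$ avoids $X\cup Y$, and some vertex $h$ of the $K_a$ is not in $X$. If $h\notin Y$, the plane part contains $K_5$. If $h\in Y$, it contains a $K_4$ with all vertices on the outer face. Both are impossible, so $G$ is $H$-minor-free. ∎
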